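\documentclass[12pt]{amsart}

\title[Algebraization and Resolution of Singularities]{Algebraization and Resolution of Singularities of Quasi-Excellent Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=2.5cm]{geometry}
\usepackage{times}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{ex}[defi]{Example}
\newtheorem{con}[defi]{Construction}
\newtheorem{rem}[defi]{Remark}

\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
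\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\begin{abstract}
We prove that Grothendieck's conjecture on resolution of singularities of quasi-excellent schemes follows, in all characteristics and dimension by dimension, from log resolution of quasi-projective schemes over fields and over Cohen rings. In positive characteristic the main step is an algebraization theorem: a Noetherian ring that is complete along an ideal, regular away from it, and of finite type over a field modulo it, is the completion of an algebra of finite type. No smoothness is assumed, and the field may be imperfect. In mixed characteristic we combine algebraization with an induction along the boundary divisor.
\end{abstract}

\maketitle

\section{Introduction}
\renewcommand{\thedefi}{\Alph{defi}}

A quasi-excellent ring can be very far from finitely generated. Nevertheless, Grothendieck conjectured that every reduced quasi-excellent scheme admits a resolution of singularities, after showing that quasi-excellence is necessary for a general resolution theorem \cite[7.9.5, 7.9.6]{EGAIV}. The purpose of this article is to prove that his conjecture follows from log resolution for schemes of finite type over fields and Cohen rings.

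For $\QQ$-schemes such a reduction is due to Temkin \cite{Tem08}, who used it to deduce the conjecture from Hironaka's theorem \cite{Hir64} for varieties. He localizes at a point of the base, completes along the closed fiber, and algebraizes the resulting formal scheme by a theorem of Elkik \cite{Elk73}. Elkik's theorem requires a \emph{smooth} generic fiber, whereas localization only provides a \emph{regular} one. These conditions differ as soon as a residue characteristic is positive, and to our knowledge no such reduction has been available there. Cossart and Piltant settled quasi-excellent threefolds \cite{CP19} by a separate argument, a decade after threefolds over differentially finite fields \cite{CP08,CP09}. Gabber's local uniformization theorem \cite{ILO14} holds in every dimension, but it allows extensions of the function field.

Our starting point is the principle that \textit{F}-finite rings are of finite type up to relatively perfect maps. By Gabber \cite[Remark 13.6]{Gab04} and Fink \cite{Fin25}, a Noetherian \textit{F}-finite ring is a \emph{quotient} of a regular ring that is relatively perfect over a polynomial ring. Such a presentation suffices to construct dualizing complexes \cite{BBST}. It does not transport resolutions, because the equations of the quotient need not be algebraic. We show that they can be made algebraic for the rings produced by localization.

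Here is the idea. Let $R$ be a $\pi$-adically complete $k[[\pi]]$-algebra, topologically of finite type, with $R[1/\pi]$ regular. The field $k$ is relatively perfect over the polynomial ring on a $p$-basis, so a map out of $k$ can be deformed by moving the $p$-basis. We adjoin finitely many variables $w$ to $R$ and move $\pi$ and finitely many members $y_i$ of the $p$-basis:
\[
\pi\mapsto \pi+\pi^2w_0,\qquad y_i\mapsto y_i+\pi^2w_i.
\]
For this new structure map, $R\langle w\rangle$ has a smooth generic fiber and is therefore algebraizable. The equations $w=0$ need not be algebraic, but any equations congruent to them modulo $\pi$ cut out a ring isomorphic to $R$.

In mixed characteristic the element $p$ cannot be moved, and we argue differently. We add the divisor $\{p=0\}$ to the boundary. Resolution in lower dimension allows us to make the scheme regular along each horizontal boundary component. The remaining singularities then lie in an open set whose generic fiber has characteristic zero.

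\subsection*{Outline and Main Results}
Section \ref{sec:alg} contains the algebraization theorem (Theorem \ref{thm:alg}).

\begin{thm}\label{thm:A}
Let $R$ be a Noetherian ring that contains a field and is complete with respect to an ideal $I$. Assume that $R/I$ is of finite type over a field $k$ and that $\Spec R\setminus V(I)$ is regular. Then there are a $k$-algebra $A$ of finite type, an ideal $\mathfrak a\subset A$, and a ring isomorphism $A^{\wedge}_{\mathfrak a}\cong R$ under which $\mathfrak a$ generates $I$.
\end{thm}

In particular, every complete equicharacteristic local ring with an isolated singularity is algebraizable, whatever its residue field. If $k$ is \textit{F}-finite, then $A\to R$ is relatively perfect by \cite[Corollary 5.4]{Fin25}. In characteristic $p$ the isomorphism cannot in general respect a given embedding of $k$ into $R$ (Example \ref{ex:notlinear}).

By a \emph{pair} $(X,Z)$ we mean a reduced quasi-excellent scheme $X$ with a nowhere dense closed subset $Z$. It is \emph{regular} at the points where $X$ is regular and $Z$ is empty or a strict normal crossings divisor. A \emph{resolution} is a blow-up with center in the non-regular locus $\Sing(X,Z)$ that makes the pair regular everywhere. A resolution of $X$ is one of $(X,\emptyset)$.

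In Section \ref{sec:pairs} we recall Temkin's localization and patching arguments and combine them with Theorem \ref{thm:A}. This already gives the following result (Theorem \ref{thm:plain}). Here and below, $d$ is a non-negative integer or $\infty$.

\begin{thm}\label{thm:B}
The following are equivalent:
\begin{enumerate}
\item[(i)] Every reduced quasi-projective scheme of dimension $\le d$ over a field of characteristic $p$ has a resolution.
\item[(ii)] Every reduced quasi-excellent $\FF_p$-scheme of dimension $\le d$ has a resolution.
\end{enumerate}
\end{thm}

For the general statement, call a pair $(Y,G)$ \emph{algebraic} if it has one of two forms:
\begin{itemize}
\item $Y$ is quasi-projective over a field, $G$ is the support of an effective Cartier divisor, and $Y\setminus G$ is regular;
\item $Y$ is flat and quasi-projective over a Cohen ring, its generic fiber is smooth, and $G$ is its special fiber.
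\end{itemize}
Section \ref{sec:boundary} provides the induction along the boundary. The main result is proved in Section \ref{sec:reduction} (Theorem \ref{thm:main}).

\begin{thm}\label{thm:C}
\begin{enumerate}
\item[(i)] If all algebraic pairs of dimension $\le d$ over fields of characteristic $p$ have resolutions, then so does every pair $(X,Z)$ with $X$ an $\FF_p$-scheme of dimension $\le d$.
\item[(ii)] If all algebraic pairs of dimension $\le d$ have resolutions, then so does every pair $(X,Z)$ with $\dim X\le d$ and $X\setminus Z$ a $\QQ$-scheme.
\end{enumerate}
\end{thm}

Every algebraic pair is covered by one of these two conclusions, so the hypotheses are also necessary. From the theorem we obtain the reduction of Grothendieck's conjecture (Corollary \ref{cor:main}).

\begin{cor}\label{cor:D}
If all algebraic pairs of dimension $\le d$ have resolutions, then every integral quasi-excellent scheme of dimension $\le d$ has a blow-up with nowhere dense center that is regular.
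\end{cor}

We do not prove resolution of singularities: the hypotheses of these three results are open for $d\ge4$. In mixed characteristic, the blow-up of Corollary \ref{cor:D} may also modify regular points, though only over finitely many primes.

\subsection*{Notation and Terminology}
All schemes are Noetherian. If a ring $R$ is complete with respect to an ideal, $R\langle w\rangle$ denotes the completion of the polynomial ring $R[w]$ in a finite tuple of variables $w$. A \emph{Cohen ring} is a complete discrete valuation ring of characteristic zero whose maximal ideal is generated by a prime number $p$.

For a closed subset $B\subset X$, a \emph{$B$-supported blow-up} is the blow-up of $X$ in a closed subscheme with support in $B$. Given a blow-up $X'\to X$ and a closed subset $Z\subset X$, we write $Z'$ for the full preimage of $Z$, unless we say that we take the strict transform.

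\renewcommand{\thedefi}{\thesection.\arabic{defi}}

\section{Algebraization without Smoothness}\label{sec:alg}

\begin{defi}
Let $T$ be a Noetherian ring, $J\subset T$ an ideal, and $\cD$ a set of derivations of $T$. We denote by $H_{\cD}(J)$ the ideal generated by $J$ and all elements
\[
g\cdot\det(\partial_if_j)_{1\le i,j\le c},
\]
where $c\ge0$, $\partial_i\in\cD$, $f_j\in J$, and $g\in T$ satisfies $gJ\subset(f_1,\dots,f_c)$.

Now let $T$ be the $\mathfrak b$-adic completion of $B[x_1,\dots,x_n]$, where $\mathfrak b$ is an ideal of a Noetherian ring $B$. We call $T/J$ \emph{rig-smooth} over $(B,\mathfrak b)$ if $H_{\cD}(J)$ contains a power of $\mathfrak b$ for $\cD=\{\partial/\partial x_1,\dots,\partial/\partial x_n\}$.
\end{defi}

Every $B$-linear derivation of $T$ is a $T$-linear combination of the $\partial/\partial x_i$. By the Cauchy--Binet formula, rig-smoothness therefore follows if $H_{\cD}(J)$ contains a power of $\mathfrak b$ for any set $\cD$ of $B$-linear derivations.

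We use the following form of Elkik's algebraization theorem \cite[Tag 0GAT]{Stacks}. Our applications to resolution need only principal ideals, for which it is \cite[Th\'eor\`eme 7]{Elk73}.

\begin{thm}\label{thm:elkik}
Let $\mathfrak b$ be an ideal of a Noetherian G-ring $B$. Every rig-smooth algebra over $(B,\mathfrak b)$ is isomorphic, over $B$, to the $\mathfrak b$-adic completion of a $B$-algebra of finite type.
\end{thm}

Let $k$ be a field, and put
\[
T=k[x_1,\dots,x_n][[\pi_1,\dots,\pi_e]],\qquad I=(\pi_1,\dots,\pi_e).
\]
If $k$ has characteristic $p$, fix a $p$-basis $\mathcal Y$ of $k$. The dual derivations $\partial_y$ of $k$, for $y\in\mathcal Y$, act on $T$ coefficientwise. If $k$ has characteristic zero, put $\mathcal Y=\emptyset$. For $\Lambda\subset\mathcal Y$, let $\cD_\Lambda$ consist of the $\partial/\partial x_i$, the $\partial/\partial\pi_j$, and the $\partial_y$ with $y\in\Lambda$.

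The next lemma is a version of Nagata's Jacobian criterion, and the proof follows the classical method of Nagata and Kiehl; see \cite[\S30]{Mat89} and \cite{Kie69}.

\begin{lem}\label{lem:jacobian}
Let $J\subset T$ be an ideal such that $\Spec(T/J)$ is regular outside $V(I)$. Then $H_{\cD_\Lambda}(J)$ contains a power of $I$ for some finite subset $\Lambda\subset\mathcal Y$.
\end{lem}
\begin{proof}
Since $T$ is Noetherian, it suffices to prove the assertion with $\Lambda=\mathcal Y$. So let $P\supset J$ be a closed point of $\Spec T\setminus V(I)$, with residue field $L$. We must show that $H_{\cD_{\mathcal Y}}(J)\not\subset P$.

The rings $T_P$ and $T_P/JT_P$ are regular. Hence there are $f_1,\dots,f_c\in J$, linearly independent in $PT_P/P^2T_P$, and $g\notin P$ with $gJ\subset(f_1,\dots,f_c)$. It is thus enough to show that the derivations in $\cD_{\mathcal Y}$ induce an injective map
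\begin{equation}\label{eq:cotangent}
PT_P/P^2T_P\longrightarrow\prod_{\cD_{\mathcal Y}}L.
\end{equation}

We may assume that $\pi_1\notin P$. Every nonzero prime of $T/P$ contains $I$, so $(T/P)[1/\pi_1]$ is a field. By the Artin--Tate lemma, $T/P$ is semilocal of dimension at most one. It follows that $T/(P^2,\pi_1)$ is an Artinian ring in which $I$ is nilpotent, so it is finite over $k$. By completeness, $T/P^2$ is generated over $k[[\pi_1]]$ by finitely many monomials in the variables. With $K=k((\pi_1))$, the map
\[
S=K[x_1,\dots,x_n,\pi_2,\dots,\pi_e]\longrightarrow T_P/P^2T_P
\]
is therefore surjective. Let $\fn\subset S$ be the preimage of $P$. Then $L=S/\fn$ is finite over $K$, and $\fn/\fn^2$ surjects onto the source of \eqref{eq:cotangent}. So it suffices to prove that $\fn/\fn^2\to\prod L$ is injective.

In characteristic zero, $L/K$ is separable. Hence $\fn/\fn^2\to\Omega_{S/K}\otimes_SL$ is injective, and we are done.

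In characteristic $p$, the field $L$ is separable over $\FF_p$. Hence
\[
\fn/\fn^2\longrightarrow\Omega_{S/\FF_p}\otimes_SL=(\Omega_{K/\FF_p}\otimes_KL)\oplus L^{n+e-1}
\]
is injective. As $L/K$ is finite, it remains to see that $\partial/\partial\pi_1$ and the $\partial_y$ define an injection $\Omega_{K/\FF_p}\to\prod K$.

For finite $\Lambda\subset\mathcal Y$, put $K_\Lambda=k^p(\mathcal Y\setminus\Lambda)((\pi_1^p))$. These fields form a downward directed family with intersection $K^p$. The set $\Lambda\cup\{\pi_1\}$ is a $p$-basis of $K$ over $K_\Lambda$, and our derivations include its dual basis.

Any finite $K^p$-linearly independent family in $K$ is linearly independent over some $K_\Lambda$. Indeed, the dimension of its space of relations over $K_\Lambda$ is constant for large $\Lambda$. The reduced echelon basis of that space is then independent of $\Lambda$, so it has entries in $K^p$ and must be empty.

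Apply this to the $p$-monomials in a finite $p$-independent subset of $K$. We find that every nonzero element of $\Omega_{K/\FF_p}$ has nonzero image in some $\Omega_{K/K_\Lambda}$, as required.
\end{proof}

The derivations $\partial/\partial\pi_j$ and $\partial_y$ are not linear over $k[\pi_1,\dots,\pi_e]$. We now change the structure map so that suitable multiples of them extend to linear derivations. Changing the coefficient field to gain separability is also the idea of the Cohen--Gabber theorem \cite{ILO14}; here the change is made generically, with new variables as parameters.

\begin{con}\label{con:twist}
Let $\Lambda\subset\mathcal Y$ be finite, and put $\Xi=\Lambda\cup\{\pi_1,\dots,\pi_e\}$. For $\xi\in\Xi$, write $\partial_\xi$ for the corresponding member of $\cD_\Lambda$. Introduce variables $w_{\xi,a}$ for $\xi\in\Xi$ and $1\le a\le e$, and set
\[
T'=T\langle w\rangle,\qquad \widetilde\xi=\xi+\sum_{a=1}^e\pi_a^2w_{\xi,a}\in T'.
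\]
We extend the derivations in $\cD_\Lambda$ to $T'$ by letting them kill $w$.

We define a ring homomorphism
\[
\sigma:B=k[t_1,\dots,t_e]\longrightarrow T',\qquad \sigma(t_j)=\widetilde\pi_j.
\]
In characteristic zero, $\sigma|_k$ is the inclusion. In characteristic $p$, the field $k$ is relatively perfect, hence formally \'etale, over the polynomial ring $\FF_p[\mathcal Y]$. So the inclusion $k\to T'/IT'$ has a unique lift $\sigma|_k$ with $\sigma(y)=\widetilde y$ for $y\in\Lambda$ and $\sigma(y)=y$ for $y\in\mathcal Y\setminus\Lambda$.

Put $\mathfrak b=(t_1,\dots,t_e)$. Since $\widetilde\pi_j\equiv\pi_j$ modulo $I^2T'$, the induced map from the $\mathfrak b$-adic completion of $B[x,w]$ to $T'$ is an isomorphism on associated graded rings. Hence it is an isomorphism, and $\sigma(\mathfrak b)T'=IT'$.
\end{con}

\begin{lem}\label{lem:twist}
If $H_{\cD_\Lambda}(J)$ contains a power of $I$, then $T'/JT'$ is rig-smooth over $(B,\mathfrak b)$ via $\sigma$.
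\end{lem}
\begin{proof}
For $\xi\in\Xi$ and $1\le a\le e$, consider the derivation
\[
\delta_{\xi,a}=\pi_a^2\,\partial_\xi-\sum_{\eta\in\Xi}\partial_\xi(\widetilde\eta)\,\frac{\partial}{\partial w_{\eta,a}}
\]
of $T'$. It kills each $\widetilde\eta$ and each $y\in\mathcal Y\setminus\Lambda$. In characteristic $p$ it therefore kills $\sigma(k)$, because $k=k^p(\mathcal Y)$. In characteristic zero it kills $k$ by construction. So $\delta_{\xi,a}$ is $B$-linear, and so is each $\partial/\partial x_i$ for the same reason. Let $\cD'$ be the set of all these derivations.

On $T$, the derivation $\delta_{\xi,a}$ equals $\pi_a^2\partial_\xi$. Consequently,
\[
\pi_a^{2|\Xi|}H_{\cD_\Lambda}(J)\subset H_{\cD'}(JT')\qquad\text{for all }a.
\]
Hence $H_{\cD'}(JT')$ contains a power of $IT'=\sigma(\mathfrak b)T'$.
\end{proof}

\begin{thm}\label{thm:alg}
Let $R$ be a Noetherian ring that contains a field and is complete with respect to an ideal $I$ generated by $e$ elements. Assume that $R/I$ is of finite type over a field $k$ and that $\Spec R\setminus V(I)$ is regular. Then $R$ is isomorphic to the $\mathfrak b$-adic completion of a $k[t_1,\dots,t_e]$-algebra $A$ of finite type, where $\mathfrak b=(t_1,\dots,t_e)$ and $\mathfrak bR=I$.
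\end{thm}
\begin{proof}
The field $k$ is formally smooth over its prime field, so $k\to R/I$ lifts to $R$. We can therefore write $R=T/J$ with $T$ as above. By Lemmas \ref{lem:jacobian} and \ref{lem:twist}, the ring $R\langle w\rangle=T'/JT'$ is rig-smooth over $(B,\mathfrak b)$. By Theorem \ref{thm:elkik}, it is the completion of a $B$-algebra $A_0$ of finite type.

Choose a tuple $w'$ in $A_0$ that is congruent to $w$ modulo $IR\langle w\rangle$. The continuous $R$-algebra endomorphism of $R\langle w\rangle$ sending $w$ to $w'$ induces the identity on the associated graded ring, so it is an automorphism. Hence
\[
R\longrightarrow R\langle w\rangle/(w')
\]
is an isomorphism. The target is the completion of $A=A_0/(w')$.
\end{proof}

\begin{ex}\label{ex:notlinear}
The embedding of $k$ must be allowed to change. Let $k=\FF_p(y_1,y_2,y_3)$, and choose $v_2,v_3\in\pi\FF_p[[\pi]]$ algebraically independent over $\FF_p$, and hence over $k$. The ring
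\[
R=k[[\pi]][x]/(x^p-y_1-v_2^py_2-v_3^py_3)
\]
is a complete discrete valuation ring. Let $L$ be its fraction field. In $\Omega_{L/\FF_p}$, the forms $dy_2$ and $dy_3$ are independent, and $dy_1=-v_2^p\,dy_2-v_3^p\,dy_3$.

Suppose that $R$ were, as a $k$-algebra, the completion of an algebra of finite type at a closed point. Then $L$ would be separable over a field $L_0\supset k$ of transcendence degree one, so $\Omega_{L_0/\FF_p}\otimes_{L_0}L\to\Omega_{L/\FF_p}$ would be injective. This forces $v_2^p,v_3^p\in L_0$, a contradiction.
\end{ex}

In mixed characteristic we only need the classical case.

\begin{lem}\label{lem:mixed}
Let $R$ be a $p$-adically complete quotient of $C\langle x\rangle$, where $C$ is a Cohen ring. If $R[1/p]$ is regular, then $R$ is the $p$-adic completion of a $C$-algebra of finite type.
\end{lem}
\begin{proof}
The characteristic zero argument for Lemma \ref{lem:jacobian} applies with $C$ and $p$ in place of $k[[\pi_1]]$ and $\pi_1$. It uses only the derivations $\partial/\partial x_i$, so $R$ is rig-smooth over $(C,(p))$. Now apply Theorem \ref{thm:elkik}.
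\end{proof}

\section{Pairs and Their Resolutions}\label{sec:pairs}

\begin{defi}
A \emph{pair} $(X,Z)$ consists of a reduced quasi-excellent scheme $X$ and a nowhere dense closed subset $Z$. It is \emph{regular} at $x\in X$ if $\cO_{X,x}$ is regular and $Z$ is defined in $\Spec\cO_{X,x}$, as a set, by the product of part of a regular system of parameters. The empty product is allowed. We write $\Sing(X,Z)$ for the set of non-regular points.

A \emph{resolution} of $(X,Z)$ is a $\Sing(X,Z)$-supported blow-up $X'\to X$ such that $(X',Z')$ is regular.
\end{defi}

Equivalently, the pair is regular at $x$ if $\cO_{X,x}$ is regular and the ideals of the irreducible components of $Z$ through $x$ are principal, with generators linearly independent in $\fm_x/\fm_x^2$. By quasi-excellence, $\Sing(X,Z)$ is closed and nowhere dense.

\begin{rem}\label{rem:blowups}
We use the following standard facts about blow-ups.
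\begin{enumerate}
\item[(i)] Blowing up commutes with flat base change \cite[Tag 0805]{Stacks}. In particular, a blow-up of an open subscheme or of a localization of $X$ extends to $X$: take the schematic closure of its center.
\item[(ii)] A $B$-supported blow-up followed by a $B'$-supported blow-up, with $B'$ the preimage of $B$, is a $B$-supported blow-up \cite[Tag 080B]{Stacks}.
\item[(iii)] Let $W\subset H\subset X$ be closed subschemes. The strict transform of $H$ in the blow-up of $X$ along $W$ is the blow-up of $H$ along $W$ \cite[Tag 080E]{Stacks}.
\item[(iv)] A proper morphism to $X$ that is an isomorphism outside $B$ is dominated by a $B$-supported blow-up \cite[Tag 081T]{Stacks}.
\end{enumerate}
A blow-up with nowhere dense center takes pairs to pairs and does not increase the dimension.
\end{rem}

The next two lemmas are Temkin's localization and patching arguments from \cite{Tem08}. We include their short proofs.

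\begin{lem}\label{lem:localization}
Let $(X,Z)$ be a pair. Assume the following for every $x\in\Sing(X,Z)$ and every blow-up $X'$ of $\Spec\cO_{X,x}$ with nowhere dense center:
\begin{quote}
If $(X',Z')$ is regular outside the closed fiber $F$, then some $F$-supported blow-up makes it regular.
\end{quote}
Then $(X,Z)$ has a resolution.
\end{lem}
\begin{proof}
Choose a $\Sing(X,Z)$-supported blow-up $f:X_1\to X$ for which the closed subset
\[
\Sigma=f(\Sing(X_1,Z_1))\subset\Sing(X,Z)
\]
is minimal, where $Z_1=f^{-1}(Z)$. Suppose that $\Sigma$ is nonempty, and let $x$ be one of its generic points. The base change of $(X_1,Z_1)$ to $\Spec\cO_{X,x}$ is regular outside the closed fiber, so it is made regular by a blow-up with center in that fiber.

The closure of this center in $X_1$ lies over $\overline{\{x\}}\subset\Sigma$. Blowing it up replaces $\Sigma$ by a subset of $\Sigma\setminus\{x\}$. By Remark \ref{rem:blowups}(ii), this contradicts minimality.
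\end{proof}

\begin{lem}\label{lem:patching}
Let $(X,Z)$ be a pair, and let $U_1,\dots,U_m$ be open subschemes that cover $B=\Sing(X,Z)$. Assume that for each $j$, every $(B\cap U_j)$-supported blow-up of the pair $(U_j,Z\cap U_j)$ has a resolution. Then $(X,Z)$ has a resolution.
\end{lem}
\begin{proof}
Suppose that a $B$-supported blow-up $(X',Z')$ is regular over $U_1,\dots,U_{j-1}$. Its restriction over $U_j$ has a resolution. The closure of the center of that resolution lies in $\Sing(X',Z')$, so blowing it up does not change the regular locus. We obtain a $B$-supported blow-up that is regular over $U_1,\dots,U_j$, and conclude by induction.
\end{proof}

Algebraization supplies the hypothesis of Lemma \ref{lem:patching}.

\begin{prop}\label{prop:transfer}
Let $R$ be a quasi-excellent ring of dimension $\le d$, and let $\pi\in R$ be a nonzerodivisor. Assume that $R[1/\pi]$ is regular and that $R/\pi$ is of finite type over a field $k$. Assume moreover that one of the following holds:
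\begin{enumerate}
\item[(a)] $R$ contains a field;
\item[(b)] $k$ has characteristic $p$, and $R[1/\pi]$ is a $\QQ$-algebra.
\end{enumerate}
Put $U=\Spec R$ and $F=V(\pi)$, and let $U'\to U$ be an $F$-supported blow-up. Then there is an algebraic pair $(Y',G')$ of dimension $\le d$, over $k$ in case (a) and over a Cohen ring of $k$ in case (b), with these properties:
\begin{enumerate}
\item[(i)] If $(Y',G')$ has a resolution, then so does $(U',F')$.
\item[(ii)] If $Y'$ has a resolution, then so does $U'$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\widehat R$ be the $\pi$-adic completion. The map $R\to\widehat R$ is regular \cite[Tag 0AH2]{Stacks}, so $\widehat R[1/\pi]$ is regular.

In case (a), Theorem \ref{thm:alg} gives a $k[t]$-algebra $A$ of finite type with $t$-adic completion $\widehat R$ and $t\widehat R=\pi\widehat R$.

In case (b), the elements $p$ and $\pi$ generate ideals with the same radical, and $p$ is a nonzerodivisor. Let $C$ be a Cohen ring of $k$. By formal smoothness, $C\to R/\pi$ lifts to $\widehat R$, and $\widehat R/p$ is then of finite type over $k$. Lemma \ref{lem:mixed} gives a $C$-algebra $A$ of finite type with $p$-adic completion $\widehat R$. We put $t=p$.

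In both cases $t$ is a nonzerodivisor in $A$, because the $t$-power torsion of $A$ embeds into its completion. Every prime of $A$ that specializes to a point of $V(t)$ comes from $\Spec\widehat R$. By flat descent, $A$ is regular at each such prime that does not contain $t$. After inverting an element congruent to $1$ modulo $t$, we may therefore assume that $A[1/t]$ is regular and that every irreducible component of $Y=\Spec A$ meets $G=V(t)$. The dimension of $Y$ can then be computed at the closed points of $G$, where $Y$ and $U$ have the same completed local rings. Thus $(Y,G)$ is an algebraic pair of dimension $\le d$.

The center of $U'\to U$ lies in an infinitesimal neighborhood of $F$. It is therefore also a closed subscheme of $Y$, supported on $G$. Let $Y'$ be its blow-up, so that $(Y',G')$ is an algebraic pair of dimension $\le d$. By flat base change,
\[
U'\times_U\Spec\widehat R\cong Y'\times_Y\Spec\widehat R.
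\]
Hence the formal completions of $U'$ along $F'$ and of $Y'$ along $G'$ are isomorphic. This isomorphism identifies the completed local rings, as well as the ideals of the irreducible components of $F'$ and $G'$. Both schemes are regular outside these subsets, so
\[
\Sing(U',F')=\Sing(Y',G')\qquad\text{and}\qquad\Sing(U',\emptyset)=\Sing(Y',\emptyset)
\]
inside $F'=G'$.

The center of a resolution of $(Y',G')$, or of $Y'$, is thus a closed subscheme of $U'$ with the required support. The same comparison, applied to the two blow-ups in this center, proves (i) and (ii).
\end{proof}

\begin{thm}\label{thm:plain}
Assume that every reduced quasi-projective scheme of dimension $\le d$ over a field of characteristic $p$ has a resolution. Then so does every reduced quasi-excellent $\FF_p$-scheme of dimension $\le d$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:localization}, it suffices to treat a blow-up $X$ of a local scheme $\Spec\cO$ that is regular outside its closed fiber $F$, using $F$-supported blow-ups. After blowing up the maximal ideal $\fm\subset\cO$, we may assume that $\fm\cO_X$ is invertible.

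Cover $F$ by finitely many affine open subsets $\Spec R$ on which $\fm R=\pi R$ is principal. Each $R/\pi$ is of finite type over $\cO/\fm$. Proposition \ref{prop:transfer}(ii) and Lemma \ref{lem:patching} now give a resolution of $X$.
\end{proof}

\section{Regularity along a Boundary Component}\label{sec:boundary}

We next show how resolving one component of the boundary makes the ambient pair regular along that component. After resolving the component, we pass to a thin neighborhood of it by dividing its equation by a high power of the equation of the singular locus. Blow-ups of this shape occur in N\'eron's smoothening process and in the reduction of local uniformization to rank one by Novacoski and Spivakovsky \cite{NS14}.

\begin{prop}\label{prop:boundary}
Let $(X,Z)$ be a pair such that $B=\Sing(X,Z)$ is contained in $Z$. Let $H,Z_1,\dots,Z_m$ be the irreducible components of $Z$ not contained in $B$, with their reduced structure, and put
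\[
Z_H=H\cap(B\cup Z_1\cup\dots\cup Z_m).
\]
Assume that every $(B\cap H)$-supported blow-up of the pair $(H,Z_H)$ has a resolution. Then there is a $B$-supported blow-up $X'\to X$ such that $(X',Z')$ is regular at every point of the strict transform of $H$.
\end{prop}
\begin{proof}
We perform several $B$-supported blow-ups. After each one we keep the letters $Z$, $B$ and $Z_H$ for the preimages, and $H$ for the strict transform. Nothing changes outside $B$.

\emph{Step 1: Cartier divisors.} The ideals of $H$ and of the $Z_j$ are invertible outside $B$. By Remark \ref{rem:blowups}(iv), a $B$-supported blow-up makes their pullbacks invertible. Call the resulting Cartier divisors $\widetilde H$ and $\widetilde Z_j$. A further blow-up makes $B$ the support of an effective Cartier divisor $E$. From now on we pull back these divisors along each blow-up. As sets,
\[
Z=E\cup\widetilde H\cup\bigcup_j\widetilde Z_j,
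\]
and $\widetilde H=H$ as schemes outside $B$.

\emph{Step 2: Resolving $H$.} The pair $(H,Z_H)$ is regular outside $B$, and it has a resolution by assumption. We blow up the center of this resolution in $X$. By Remark \ref{rem:blowups}(iii), the pair $(H,Z_H)$ becomes regular.

Let $D_j\subset H$ be the closure of $(H\cap\widetilde Z_j)\setminus B$. It is a union of irreducible components of $Z_H$ and is regular outside $B$. Different $D_j$ have no common component. If two components of the same $D_j$ meet, their intersection lies in $B$, and we blow it up. This keeps $(H,Z_H)$ regular, separates the two components, and keeps disjoint components disjoint. After finitely many such steps, every $D_j$ is regular.

The divisor $\widetilde Z_j|_H$ is the sum of $D_j$ and an effective divisor supported on $E|_H$. Choose $M\ge1$ with
\[
\widetilde Z_j|_H\le D_j+M\,E|_H\qquad\text{for all }j.
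\]
The coherent sheaf $\mathcal I_H/\mathcal I_{\widetilde H}$ is supported on $E$, so we can also choose $c\ge0$ with $\mathcal I_E^c\,\mathcal I_H\subset\mathcal I_{\widetilde H}$.

\emph{Step 3: A thin neighborhood.} Put $N=M+c$, and let $X'\to X$ be the blow-up of the ideal $\mathcal I_{\widetilde H}+\mathcal I_E^N$. Its center lies in $B$. The ideal restricts to the invertible ideal $\mathcal I_E^N\cO_H$ on $H$, so the strict transform $H'$ maps isomorphically to $H$.

Let $x\in H\cap B$, and let $x'\in H'$ be the point above it. We must show that $(X',Z')$ is regular at $x'$. Put $A=\cO_{X,x}$, and let $\fs\subset A$ be the ideal of $H$. Let $a$, $z$ and $\varphi_j$ be local equations of $E$, $\widetilde H$ and $\widetilde Z_j$. The point $x'$ lies in the chart $A[z']$, where $z'=z/a^N$. Since $a^c\fs\subset zA$, we have
\begin{equation}\label{eq:thin}
\fs\subset a^Mz'A[z'].
\end{equation}

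The map $A[1/a]\to(A/\fs)[1/a]$ restricts to a surjection $A[z']\to A/\fs$ that kills $z'$. Its kernel is generated by $\fs$ and $z'$, and hence, by \eqref{eq:thin}, by $z'$ alone. So $A'=\cO_{X',x'}$ satisfies $A'/z'A'=A/\fs$. This quotient is regular and $z'$ is a nonzerodivisor. Therefore $A'$ is regular.

Choose $\tau_1,\dots,\tau_q\in A$ whose images define the components of $B\cap H$ at $x$. Choose $s_j\in A$ whose image defines $D_j$ if $x\in D_j$, and put $s_j=1$ otherwise. Since $(H,Z_H)$ is regular, the $\tau_i$ and the non-units among the $s_j$ form part of a regular system of parameters of $A/\fs$. In multi-index notation, there are units $u,u_j\in A$ with
\[
a\equiv u\,\tau^\alpha,\qquad\varphi_j\equiv u_js_j\,\tau^{\beta_j}\pmod{\fs},
\]
where all entries of $\alpha$ are positive and $\beta_j\le M\alpha$.

By \eqref{eq:thin}, we have $a-u\tau^\alpha\in az'A'$. Thus $a$ is a unit multiple of $\tau^\alpha$ in $A'$. In particular, $\tau^{\beta_j}$ divides $a^M$, and \eqref{eq:thin} gives
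\[
\varphi_j=\tau^{\beta_j}s_j'\qquad\text{with}\qquad s_j'\in u_js_j+z'A'.
\]
Finally, $z=a^Nz'$. It follows that $Z'$ is defined at $x'$ by the product of $z'$, the $\tau_i$, and the non-units among the $s_j'$. Reducing modulo $z'$ shows that these elements form part of a regular system of parameters of $A'$.
\end{proof}

\section{Reduction to Algebraic Pairs}\label{sec:reduction}

\begin{thm}\label{thm:main}
Let $(X,Z)$ be a pair with $\dim X\le d$. It has a resolution in each of the following cases:
\begin{enumerate}
\item[(i)] $X$ is an $\FF_p$-scheme, and all algebraic pairs of dimension $\le d$ over fields of characteristic $p$ have resolutions.
\item[(ii)] $X\setminus Z$ is a $\QQ$-scheme, and all algebraic pairs of dimension $\le d$ have resolutions.
\end{enumerate}
\end{thm}
\begin{proof}
Lemma \ref{lem:localization} only involves local rings, which have finite dimension. We may therefore assume that $d$ is finite, and we prove both statements together by induction on $d$. For $d=0$, every pair is regular.

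\emph{The local problem.} By Lemma \ref{lem:localization}, we may assume that $X$ is a blow-up of a reduced local scheme $\Spec\cO$ of positive dimension, that $Z$ is the preimage of a closed subset of $\Spec\cO$, and that $(X,Z)$ is regular outside the closed fiber $F$. We must make the pair regular by an $F$-supported blow-up. The conditions on the characteristic in (i) and (ii) are preserved by this reduction.

Either $Z$ contains $F$ or $Z$ is empty. In the second case we replace $Z$ by $F$, which only strengthens the desired conclusion. After blowing up the maximal ideal $\fm\subset\cO$, we may also assume that $\fm\cO_X$ is invertible. Thus
\[
\Sing(X,Z)\subset F\subset Z.
\]
Let $H_1,\dots,H_r$ be the irreducible components of $Z$ not contained in $F$.

\emph{Regularity along the $H_i$.} Let $H$ be one of the $H_i$. We check the hypothesis of Proposition \ref{prop:boundary}. Since $\dim H<d$, it follows from the induction hypothesis if $H$ is an $\FF_p$-scheme for some prime $p$.

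Otherwise we are in case (ii), and the generic point of $H$ has characteristic zero. We claim that $H\setminus Z_H$ is a $\QQ$-scheme. Suppose that $x\in H\setminus Z_H$ has residue characteristic $p$. In the regular local scheme $\Spec\cO_{X,x}$, the set $Z$ equals the irreducible divisor $H$, and it contains the nonempty divisor $V(p)$. This forces $H\subset V(p)$, a contradiction. So the induction hypothesis again applies to $(H,Z_H)$ and to its blow-ups.

We apply Proposition \ref{prop:boundary} successively to $H_1,\dots,H_r$, passing to strict transforms each time. Every center lies in the current singular locus of the pair. It is therefore disjoint from the components already treated, and it creates no new component of $Z$ outside $F$. In the end,
\[
\Sing(X,Z)\subset F\setminus(H_1\cup\dots\cup H_r).
\]

\emph{Algebraization.} Cover $\Sing(X,Z)$ by finitely many affine open subsets $U=\Spec R$ that are disjoint from all $H_i$ and on which $\fm R=\pi R$ is principal. Then $Z\cap U=V(\pi)$, the ring $R[1/\pi]$ is regular, and $R/\pi$ is of finite type over $k=\cO/\fm$.

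In case (i), and in case (ii) when $k$ has characteristic zero, the ring $R$ contains a field. In the remaining case, $k$ has positive characteristic and $R[1/\pi]$ is a $\QQ$-algebra. So Proposition \ref{prop:transfer}(i) applies, and every $V(\pi)$-supported blow-up of $(U,Z\cap U)$ has a resolution. By Lemma \ref{lem:patching}, the pair $(X,Z)$ has a resolution. Its center lies in $F$, which completes the proof.
\end{proof}

\begin{cor}\label{cor:main}
Assume that all algebraic pairs of dimension $\le d$ have resolutions. Let $(X,Z)$ be a pair with $X$ integral of dimension $\le d$.
\begin{enumerate}
\item[(i)] If the function field of $X$ has positive characteristic, then $(X,Z)$ has a resolution.
\item[(ii)] If it has characteristic zero, there are an integer $n\ge1$ and a blow-up $X'\to X$, supported on $\Sing(X,Z)\cup V(n)$, such that $X'$ is regular and the preimage of $Z\cup V(n)$ is a strict normal crossings divisor.
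\end{enumerate}
\end{cor}
\begin{proof}
Part (i) is Theorem \ref{thm:main}(i). For (ii), resolve $(X_\QQ,Z_\QQ)$ by Theorem \ref{thm:main}(ii), and extend this resolution to a $\Sing(X,Z)$-supported blow-up $X_1\to X$. Let $Z_1$ be the preimage of $Z$. The closed set $\Sing(X_1,Z_1)$ has finitely many generic points, all of positive characteristic. Hence it lies in $V(n)$ for some $n\ge1$.

Put $Z_2=Z_1\cup V(n)$. Then $(X_1,Z_2)$ is a pair that is regular outside $V(n)$. Let $X_1^\circ$ be obtained from $X_1$ by inverting all integers prime to $n$. The complement of $Z_2$ in $X_1^\circ$ is a $\QQ$-scheme, so Theorem \ref{thm:main}(ii) gives a resolution of this localized pair.

Its center is a closed subscheme of $X_1^\circ\otimes\ZZ/n^m=X_1\otimes\ZZ/n^m$ for some $m$, and hence of $X_1$. Blowing it up in $X_1$ makes the pair regular over $V(n)$ and changes nothing elsewhere.
\end{proof}

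Taking the disjoint union over the irreducible components, we conclude under the same hypothesis that every reduced quasi-excellent scheme of dimension $\le d$ receives a proper birational morphism from a regular scheme.

\begin{rem}
The proofs use algebraic pairs only over finitely generated extensions of the residue fields of $X$, and over the Cohen rings of such extensions. In particular, resolution of reduced \textit{F}-finite schemes is equivalent to resolution of reduced quasi-projective schemes over \textit{F}-finite fields. The argument does not reduce the problem further to perfect ground fields.
\end{rem}

\end{document}
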